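\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\rmax}{\operatorname{rmax}}
\newcommand{\rmin}{\operatorname{rmin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\begin{center}
{\LARGE\bf The complement of a connected curve\\[1mm]
in $\PP^n$ is $(n-1)$-complete}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
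\end{center}

\begin{abstract}
Let $A\subset\PP^n$ be a complex algebraic curve, possibly singular
and reducible. We prove that $\PP^n\setminus A$ is $(n-1)$-complete in
the sense of Andreotti and Grauert if and only if $A$ is connected.
In particular, the complement of every connected curve in $\PP^3$ is
2-complete, as it would be if the curve were an intersection of two
surfaces. The proof projects the curve from one of its points and
glues $\omega^2$-plurisubharmonic functions along the components of
the resulting plane curve. As an application, we find for each Zariski
open subset of $\PP^3$ the least $q$ for which it is $q$-complete.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Space curves and $q$-completeness}

Let $X$ be a complex manifold of dimension $n$. A smooth real function
$\phi$ is called {\bf $q$-convex} at a point if $dd^c\phi$ has at
least $n-q+1$ positive eigenvalues there. The manifold is
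{\bf $q$-complete} if it has an exhaustion function which is
$q$-convex at every point. The 1-complete manifolds are the Stein
manifolds, and every connected non-compact $X$ is $n$-complete
(\cite{GW}). On a $q$-complete manifold, coherent analytic sheaves
have no cohomology in degrees $\geq q$ (\cite{AG}).

If $A\subset\PP^n$ is the common zero set of $q$ homogeneous
polynomials, then $\PP^n\setminus A$ is $q$-complete. The classical
problem whether every connected curve in $\PP^3$ is the intersection
of two surfaces therefore has an analytic counterpart.

\medskip
{\em Is the complement of every connected curve in $\PP^3$ a
2-complete manifold?}
\medskip

A negative answer would give a connected curve which needs three
equations. We show that the answer is positive, and that the same is
true in all dimensions. By a {\bf curve} we mean a non-empty reduced
projective algebraic set of pure dimension one.

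\begin{theorem}\label{main}
Let $A\subset\PP^n$ be a curve, $n\geq 2$. Then $\PP^n\setminus A$ is
$(n-1)$-complete if and only if $A$ is connected.
\end{theorem}

\begin{proof}
The main case, $n=3$, is Theorem \ref{three}. The rest is proved in
Subsection \ref{higher}.
\end{proof}

The number $n-1$ cannot be lowered, because $\PP^n\setminus A$
contains a linear subspace of dimension $n-2$. For $n=3$ the theorem
supplies the missing case of the following classification.

\begin{corollary}\label{classif}
Let $A\subsetneq\PP^3$ be a non-empty algebraic subset. The least $q$
such that $\PP^3\setminus A$ is $q$-complete equals
\begin{itemize}
\item $1$, if $A$ has pure dimension two;
\item $3$, if $A$ is disconnected or is a point;
\item $2$, in all other cases.
\end{itemize}
\end{corollary}

\begin{proof}
See Subsection \ref{zariski}.
\end{proof}

We do not decide whether a connected space curve is an intersection
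of two surfaces. Theorem \ref{main} shows that $q$-completeness gives
no obstruction to this.

\subsection{The use of $\omega^q$-plurisubharmonic functions}

The usual difficulty with $q$-convex functions is that neither their
sums nor their maxima are $q$-convex. Verbitsky \cite{V} avoids it by
passing to a smaller class. On a K\"ahler manifold $(M,\omega)$, a
function $\phi$ is {\bf $\omega^q$-plurisubharmonic} if
$dd^c\phi\wedge\omega^{q-1}$ is positive. These functions form a
convex cone, stable under regularized maximum. Strictly
$\omega^q$-plurisubharmonic functions exist near each compact
subvariety of dimension less than $q$. Moreover, they can be glued to
almost plurisubharmonic functions with a pole along that subvariety
(\cite[Section 4]{V}).

We apply this idea with $q=2$ to curves in $\PP^2$, where
$\omega^2$-plurisubharmonic means subharmonic. No function is strictly
plurisubharmonic along a whole compact curve. Within the cone of
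$\omega^2$-plurisubharmonic functions, however, the failure can be
confined to a small disc on each irreducible component. Convexity of
the cone lets us treat one component at a time, keeping the positivity
gained at the earlier steps (Proposition \ref{plane}).

\subsection{Outline of the proof}

Let $A\subset\PP^3$ be a connected curve. We surround its components
by compact neighbourhoods, called tubes. Each tube carries a 2-convex
function which tends to $+\infty$ at the curve. On the boundary of the
tube, this function is strictly plurisubharmonic outside a subset which
we call the edge. It is then enough to find, on the complement of the
tubes, a 2-convex function which is strictly plurisubharmonic on the
edges (Theorem \ref{gluing}).

That function is obtained from an $\omega^2$-plurisubharmonic function
on $\PP^2\setminus\{t\}$, by means of the projection from a point
$p\in A$. The line lying over $t$ has to be contained in one of the
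tubes. We build such a tube from a piece of a cone with vertex $p$
(Proposition \ref{cone}). Connectedness is used to find the small
discs mentioned above: each new component of $A$ enters the tube around
an earlier one.

\subsection{Earlier results}

Barth \cite{B} proved that the complement of a submanifold of
codimension $q$ in $\PP^n$ has an exhaustion function which is
$q$-convex outside a compact set. This complement need not be
$q$-complete, even when the submanifold is connected; the Veronese
surface in $\PP^5$ is an example. M. Peternell showed that it is
$(2q-1)$-complete (\cite{P2}), and that it has an exhaustion which is
$q$-convex with corners (\cite{P1}). The smoothing theorem of
Diederich and Forn\ae ss \cite{DF} turns the latter into an
$(n-[n/q]+1)$-convex exhaustion. For curves, where $q=n-1$, and for
$n\geq3$, neither bound improves on the $n$-completeness of an
arbitrary open manifold. To our knowledge, Theorem \ref{main} was open
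even for smooth curves in $\PP^3$. For background on this circle of
problems, see \cite{C2}.

More was known about cohomology. Hartshorne \cite{H1} proved that the
algebraic cohomological dimension of $\PP^n\setminus A$ is less than
$n-1$ exactly when $A$ is connected and of positive dimension. The
analytic groups $H^{n-1}(\PP^n\setminus A,\mathcal F)$ were studied by
Barth \cite{B} and Col\c toiu \cite{C1}. For complements in a Stein
manifold, where connectedness plays no role, $(n-1)$-completeness is
due to Col\c toiu and Diederich \cite{CD}.

Several of our tools are borrowed. The cone of
$\omega^q$-plurisubharmonic functions goes back to Wu \cite{W}.
Subharmonic functions were used to produce $n$-convex exhaustions in
\cite{GW} and \cite{D}. Passing from plurisubharmonic to $q$-convex
functions by a smoothed minimum is a standard device; compare
\cite{P3}. Projection from a point of the curve is the starting point
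of Kneser's proof that a space curve is cut out by three equations
(\cite{K}).

\section{$\omega^2$-plurisubharmonic functions on the plane}

\subsection{Regularized maximum and minimum}

We abbreviate ``plurisubharmonic'' to ``psh''. A smooth function on a
manifold is said to be strictly psh, or $q$-convex, {\em on a subset}
if its Levi form on the ambient tangent space has this property at each
point of the subset. Distances in $\PP^n$ refer to the Fubini--Study
metric $\omega=dd^c\log|z|^2$.

Fix a smooth even convex function $\eta$ with $\eta(s)=|s|$ for
$|s|\geq1$, and put
\[
\rmax(x,y)=\frac{x+y+\eta(x-y)}2,\qquad
\rmin(x,y)=\frac{x+y-\eta(x-y)}2 .
\]
Where $|x-y|\geq1$, these functions agree with $\max$ and $\min$,
together with all derivatives. Also $\min-\frac12\leq\rmin\leq\min$.
For smooth functions $f,g$ and $\tau=f-g$ we have
\begin{align}
dd^c\rmax(f,g)&=\lambda\,dd^cf+(1-\lambda)\,dd^cg
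   +\kappa\,d\tau\wedge d^c\tau,\label{max}\\
dd^c\rmin(f,g)&=(1-\lambda)\,dd^cf+\lambda\,dd^cg
   -\kappa\,d\tau\wedge d^c\tau,\label{min}
\end{align}
with functions $0\leq\lambda\leq1$ and $\kappa\geq0$. The last term
vanishes on $\ker\partial\tau$. We allow one argument of $\rmax$ to
tend to $-\infty$, and one argument of $\rmin$ to tend to $+\infty$.
Near such a point the result equals the other argument.

A function on an analytic set is (strictly) psh if it is locally the
restriction of a (strictly) psh function. We shall use three classical
results.

\begin{theorem}\label{quoted}\
\begin{description}
\item[(i)] (Forn\ae ss--Narasimhan, \cite[Theorem 5.3.1]{FN}.)
A continuous real function on an analytic set is psh if its pullback
to every holomorphic disc is subharmonic.
\item[(ii)] (Richberg, \cite{R}; see also \cite{D}.)
Let $Y$ be a closed analytic subset of a complex manifold, possibly the
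whole manifold, and let $\psi$ be a continuous strictly psh function
on $Y$. Then there is a smooth strictly psh function on a neighbourhood
of $Y$ which differs from $\psi$ by less than 1 on $Y$.
\item[(iii)] (Takeuchi, \cite{T}.)
If $\Omega\subset\PP^n$ is a Stein open subset, then the function
$-\log\dist(\cdot,\PP^n\setminus\Omega)$ is strictly psh on $\Omega$.
\end{description}
\end{theorem}

\subsection{Gluing along a plane curve}

\begin{lemma}\label{near}
Let $\Gamma\subset\PP^2$ be an irreducible curve, and $U\subset\PP^2$
an open set which meets $\Gamma$. Then there is a smooth function $v$
on $\PP^2$ such that $dd^cv\wedge\omega>0$ on $\Gamma$ and $dd^cv>0$
on $\Gamma\setminus U$.
\end{lemma}

\begin{proof}
Choose a smooth point $x\in\Gamma\cap U$ and a neighbourhood
$U'\Subset U\setminus\Sing\Gamma$ of $x$. The variety
$\Gamma\setminus\{x\}$ is affine, so it carries a smooth strictly psh
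function. Theorem \ref{quoted} (ii) and a cut-off give a smooth
function $v_0$ on $\PP^2$ with $dd^cv_0>0$ on $\Gamma\setminus U'$.

Let $P$ be the reduced equation of $\Gamma$, and put
$\|P\|^2=|P(z)|^2/|z|^{2\deg P}$. The form $dd^c\|P\|^2$ is
semipositive at the points of $\Gamma$, and non-zero at its smooth
points. Hence $v=v_0+b\|P\|^2$ has both properties for large $b$.
\end{proof}

\begin{definition}
Fix a point $t\in\PP^2$. A smooth function $u$ on
$\PP^2\setminus\{t\}$ is called {\bf admissible} if
$dd^cu\wedge\omega\geq\delta\omega^2$ for some constant $\delta>0$.
\end{definition}

Admissible functions exist. If $t=[1:0:0]$, a direct computation shows
that $u=|z|^2/(|z_1|^2+|z_2|^2)$ satisfies
$2\,dd^cu\wedge\omega=u\,\omega^2\geq\omega^2$.

The next proposition adapts the gluing argument of \cite[Section 4]{V}.

\begin{proposition}\label{plane}
Let $u$ be an admissible function which is strictly psh on a compact
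set $K\subset\PP^2\setminus\{t\}$. Let $\Gamma\subset\PP^2$ be an
irreducible curve, and $K'\subset\Gamma\setminus\{t\}$ a compact set.
Assume that $\Gamma\not\subset K\cup K'$. Then there is an admissible
function which is strictly psh on $K\cup K'$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{near} to $U=\PP^2\setminus(K\cup K')$. Multiplying
$v$ by a large constant, we may assume that $dd^c(u+v)>0$ on $K'$.
Let $W$ be an open neighbourhood of $\Gamma$ such that
$dd^cv\wedge\omega>0$ on $W$ and $dd^cv>0$ on $W\cap K$. Choose
$\epsilon>0$ with
\[
dd^cu\wedge\omega\geq2\epsilon\,\omega^2\ \text{ on }\PP^2\setminus\{t\},
\qquad dd^cu\geq2\epsilon\,\omega\ \text{ on }K.
\]

The function $\theta=\frac1{\deg P}\log\|P\|^2$ tends to $-\infty$ at
$\Gamma$ and satisfies $dd^c\theta=-\omega$ elsewhere. Take $b$ so
large that $\epsilon\theta+b>v+2$ outside $W$, and put
\[
w=\rmax(v,\epsilon\theta+b).
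\]
This is a smooth function on $\PP^2$, equal to $v$ near $\Gamma$.
By \eqref{max},
\[
dd^cw\geq\lambda\,dd^cv-\epsilon\,\omega,
\]
where $\lambda\geq0$, and $\lambda=0$ outside $W$. Therefore $u+w$ is
admissible and strictly psh on $K$. It equals $u+v$ near $K'$, so it
is strictly psh on $K'$ as well.
\end{proof}

\section{Tubes around a curve in $\PP^3$}

\subsection{Gluing of tubes}

\begin{definition}
A {\bf tube} around a curve $C\subset\PP^3$ is a triple $(H,\rho,N)$
with the following properties.
\begin{description}
\item[(i)] $H$ is a compact neighbourhood of $C$, and $\rho$ is a
smooth function on $V\setminus C$, for some open set $V\supset H$.
\item[(ii)] $H\setminus C=\{\rho\geq0\}$. The function $\rho$ is
2-convex on this set and tends to $+\infty$ at $C$.
\item[(iii)] $N$ is a closed subset of $H\setminus C$, and $\rho$ is
strictly psh on the closure of $H\setminus(C\cup N)$ in $H\setminus C$.
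\end{description}
The compact set $e=N\cap\{\rho=0\}$ is called the {\bf edge} of the
tube. We write $H^\circ$ for the open set $C\cup\{\rho>0\}$.
\end{definition}

\begin{theorem}\label{gluing}
Let $A_1,\dots,A_k\subset\PP^3$ be curves. For each $j$ let
$(H_j,\rho_j,N_j)$ be a tube around $A_j$, with edge $e_j$. Put
$A=\bigcup A_j$ and $O=\bigcup H_j^\circ$. Assume the following.
\begin{description}
\item[(a)] For $i<j$ one has $N_i\cap A_j=\emptyset$ and
$e_i\cap H_j=\emptyset$.
\item[(b)] There is a smooth function $\phi_0$ on $\PP^3$ which is
2-convex on $\PP^3\setminus O$ and strictly psh on
$(e_1\cup\dots\cup e_k)\setminus O$.
\end{description}
Then $\PP^3\setminus A$ is 2-complete.
\end{theorem}

\begin{proof}
For $\epsilon>0$ put
\[
O_\epsilon=A\cup\bigcup_j\{\rho_j>\epsilon\},\qquad
e_j^\epsilon=N_j\cap\{\rho_j\leq\epsilon\}.
\]
As $\epsilon\to0$, the compact sets $\PP^3\setminus O_\epsilon$ and
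$e_j^\epsilon$ decrease to $\PP^3\setminus O$ and $e_j$. We can
therefore fix $\epsilon$ so that (a) and (b) remain true with
$O_\epsilon$ and $e_j^\epsilon$ in place of $O$ and $e_j$.

Let $G_j$ be a smooth convex function which vanishes on $(-\infty,0]$
and has positive derivative on $[\epsilon,\infty)$. Extended by zero,
$\beta_j=G_j\circ\rho_j$ is a smooth non-negative function on
$\PP^3\setminus A_j$. It tends to $+\infty$ at $A_j$, and on
$H_j\setminus A_j$ it satisfies
\[
dd^c\beta_j\geq G_j'(\rho_j)\,dd^c\rho_j .
\]
Thus $dd^c\beta_j$ is semipositive outside $N_j$. At each point of
$N_j$ it is semipositive on some complex plane.

We choose $G_k,G_{k-1},\dots,G_1$, in this order, so that
\begin{align}
&\phi_0+\beta_j\ \text{ is strictly psh on }
   \{\rho_j\geq\epsilon\}\setminus N_j,\label{off}\\
&\phi_0+\beta_j+\beta_{j+1}+\dots+\beta_k\ \text{ is 2-convex on }
   \{\rho_j\geq\epsilon\}\cap N_j.\label{on}
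\end{align}
To see that this is possible, consider the compact set
$\{\epsilon\leq\rho_j\leq r\}$. On this set the two largest
eigenvalues of $dd^c\rho_j$ have a positive lower bound. Outside $N_j$
the same holds for all three eigenvalues. By (a), the functions
$\beta_{j+1},\dots,\beta_k$ are smooth near $N_j$. Hence \eqref{off}
and \eqref{on} hold as soon as $G_j'$ exceeds a certain locally
bounded function on $[\epsilon,\infty)$.

The function $\phi=\phi_0+\sum\beta_j$ is an exhaustion of
$\PP^3\setminus A$. We check that it is 2-convex at a point $x\notin A$.

Suppose first that $x$ lies in no $N_j$. Then all the forms
$dd^c\beta_j$ are semipositive at $x$. If $x\in O_\epsilon$, then
$\phi$ is strictly psh at $x$ by \eqref{off}. Otherwise $\phi_0$ is
2-convex at $x$, and so is $\phi$.

Now let $j$ be the smallest index with $x\in N_j$. The forms
$dd^c\beta_i$ with $i<j$ are semipositive at $x$. If
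$\rho_j(x)\geq\epsilon$, we conclude by \eqref{on}. If
$\rho_j(x)<\epsilon$, then $x\in e_j^\epsilon$, so $x\notin H_i$ for
$i>j$, and the corresponding $\beta_i$ vanish near $x$. In this case
the function $\phi_0+\sum_{i<j}\beta_i$ is strictly psh at $x$.
Indeed, either $\rho_i(x)>\epsilon$ for some $i<j$, and \eqref{off}
applies, or $x\in e_j^\epsilon\setminus O_\epsilon$, and (b) applies.
After adding $\beta_j$, the Levi form is still positive on a plane.
\end{proof}

\subsection{Construction of a tube from a sheet}

\begin{definition}
A {\bf sheet} around a curve $C\subset\PP^3$ is a locally closed
analytic set $T\supset C$ of pure dimension two which admits a
continuous function $\psi:T\to(0,+\infty]$ such that
\begin{itemize}
\item $\psi^{-1}(+\infty)=C$, and $\psi$ is strictly psh on
$T\setminus C$;
\item the set $\{\psi\geq s\}$ is compact for each $s>0$.
\end{itemize}
\end{definition}

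\begin{lemma}\label{tube}
Let $T$ be a sheet around $C$, and $L\subset T$ a compact set. Then
there is a compact set $E\subset T\setminus(C\cup L)$ with the
following property. Let $W_1\supset T$ and $W_2\supset E$ be open
subsets of $\PP^3$, and let $B\subset\PP^3$ be a closed set with
$B\cap T\subset C$. Then there is a tube $(H,\rho,N)$ around $C$, with
edge $e$, such that
\[
L\subset H^\circ,\qquad H\subset W_1,\qquad N\cap B=\emptyset,\qquad
e\subset W_2\setminus T .
\]
\end{lemma}

\begin{proof}
{\em Step 1: extension of $\psi$.}
Let $V$ be an open set in which $T$ is closed. Replace $\psi$ by
$b\psi-3$, with $b$ so large that the new function exceeds 4 on $L$.
Apply Theorem \ref{quoted} (ii) to $T\setminus C\subset V\setminus C$.
We obtain a smooth strictly psh function, again denoted by $\psi$, on
a neighbourhood $\Omega_1$ of $T\setminus C$. Put $\psi=+\infty$ on $C$.
Then $\psi>3$ on $L$, and the sets
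\[
T_0=T\cap\{\psi\geq0\},\qquad E=T\cap\{0\leq\psi\leq2\}
\]
are compact. This defines $E$.

Replace $\Omega_1$ by a union of small balls centred at the points
$y\in T\setminus C$, of radius less than $\frac12\dist(y,C)$, on which
$|\psi-\psi(y)|<1$. Then $\psi(x)\to+\infty$ as $x\in\Omega_1$
approaches $C$. By a partition of unity on $V\setminus C$, glue $\psi$
to any smooth function which tends to $+\infty$ at $C$, without
changing it near $T\setminus C$. The result is a continuous function
$\psi:V\to(-\infty,+\infty]$, smooth on $V\setminus C$ and infinite on
$C$. It is strictly psh on an open set $\Omega$ with
\[
T\setminus C\subset\Omega\subset V\setminus(C\cup B).
\]

{\em Step 2: a function with a pole along $T$.}
If $U\subset V$ is a small coordinate ball centred at a point of $T$,
then $U\setminus T$ is Stein. Near the centre, the distance to the
complement of $U\setminus T$ is the distance to $T$. By Theorem
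\ref{quoted} (iii), we may shrink $V$ around $T$ so that
$V\subset W_1$ and $-\log\dist(\cdot,T)$ is strictly psh on
$V\setminus T$. Theorem \ref{quoted} (ii) then gives a smooth strictly
psh function $\alpha$ on $V\setminus T$ which tends to $+\infty$ at
$T$. Put $\alpha=+\infty$ on $T$.

{\em Step 3: the tube.}
Choose an open set $V'$ with $T_0\subset V'\Subset V$. As
$c\to\infty$, the compact sets
\[
Q_c=\{x\in\overline{V'}\ |\ \alpha(x)\geq c,\ \psi(x)\geq0\}
\]
decrease to $T_0$, and the sets $Q_c\cap\{\psi\leq2\}$ decrease to $E$.
Fix $c$ with
\begin{equation}\label{choice}
Q_c\subset V',\qquad Q_c\cap\{\psi\leq2\}\subset W_2\cap\Omega .
\end{equation}
The set $Q_c\setminus(\Omega\cup C)$ does not meet $T$. On this set
$\psi>2$, and the sublevel sets of $\psi$ are compact. Hence there is
a smooth convex function $\chi$, with $\chi(s)=s$ for $s\leq1$, such
that
\begin{equation}\label{chi}
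\chi\circ\psi>\alpha-c+1\quad\text{on }Q_c\setminus(\Omega\cup C).
\end{equation}
On $V'\setminus C$ define the smooth function
\[
\rho=\rmin(\alpha-c,\ \chi\circ\psi),
\]
and put
\[
H=C\cup\{\rho\geq0\},\qquad
N=\{x\in H\setminus C\ |\ \ |\alpha(x)-c-\chi(\psi(x))|\leq1\}.
\]
The function $\rho$ tends to $+\infty$ at $C$. Since
$\rmin\leq\min$, the set $H$ is a closed subset of $Q_c$. It is
therefore a compact neighbourhood of $C$, contained in $W_1$.

Near a point of $H\setminus(C\cup\Omega)$ we have $\rho=\alpha-c$, by
\eqref{chi}. Near a point of $T\setminus C$ we have
$\rho=\chi\circ\psi$. On $\Omega\setminus T$ both arguments of $\rmin$
are strictly psh, so $\rho$ is 2-convex by \eqref{min}. It is strictly
psh wherever the two arguments differ by at least 1. Thus
$(H,\rho,N)$ is a tube, and $N\subset\Omega\setminus T$. In particular,
$N\cap B=\emptyset$.

On the edge, the smaller argument of $\rmin$ is at most $\frac12$, so
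$\psi\leq\chi\circ\psi\leq\frac32$. Hence $e\subset W_2\setminus T$ by
\eqref{choice}. Finally, $\rho=\chi\circ\psi>0$ on $L\setminus C$.
\end{proof}

\subsection{Sheets on a cone}

In this subsection, $S\subset\PP^3$ is the cone with vertex $o$ over an
irreducible plane curve $\Gamma$, and $C\subset S$ is a curve. The
lines of $S$ through $o$ are called {\bf rulings}. We assume that
\begin{equation}\label{assume}
\text{$S$ is a plane, or no component of $C$ is a ruling.}
\end{equation}
Let $\nu:\tilde S\to S$ be the normalization, and $D\subset\tilde S$
the union of the one-dimensional components of $\nu^{-1}(C)$. Then
$\nu(D)=C$.

The set $\nu^{-1}(C)$ usually has isolated points as well. They occur
where a second branch of $S$ crosses $C$, and they prevent
$S\setminus C$ from being Stein. The sheet constructed below omits these
branches.

We recall the structure of $\tilde S$. The blow-up of $\PP^3$ at $o$ is
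a $\PP^1$-bundle over $\PP^2$. Its pullback to the normalization of
$\Gamma$ is a smooth ruled surface $\widehat S$, with a section
$\Sigma$ of self-intersection $-\deg\Gamma$. The surface $\tilde S$ is
obtained by contracting $\Sigma$ to a point $\tilde o$, which is the
only preimage of $o$. The preimage of a ruling in $\tilde S$ is a
finite union of curves. Each of them is mapped isomorphically onto the
ruling, and they meet only at $\tilde o$.

\begin{claim}\label{affine}
The surface $Y=\tilde S\setminus D$ is affine.
\end{claim}

\begin{proof}
This is clear if $S$ is a plane. Otherwise let
$\widehat D\subset\widehat S$ be the strict transform of $D$, and let
$f$ be a fibre. By \eqref{assume}, $\widehat D\cdot f>0$. A divisor on
$\widehat S$ is ample if it has positive intersection with both $f$ and
$\Sigma$ (\cite[V.2.20]{H2}).

If $o\in C$, then $\widehat D\cdot\Sigma>0$. Hence
$m\widehat D+\Sigma$ is ample for large $m$, and $Y$ is the complement
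of its support. If $o\notin C$, then $\widehat D\cdot\Sigma=0$. In this
case $D$ is a Cartier divisor on $\tilde S$, numerically equivalent to
a positive multiple of $\nu^*\mathcal O(1)$, and so it is ample.
\end{proof}

\begin{proposition}\label{cone}
Let $Z\subset S\setminus C$ be a finite set.
\begin{description}
\item[(i)] Every neighbourhood of $C$ contains a sheet
$T\subset S\setminus Z$ around $C$.
\item[(ii)] Assume that $o\in C$. Let $\ell$ be a ruling which does
not meet $Z$ and is not contained in $C\cup\Sing S$. Then there is a
sheet $T\subset S\setminus Z$ around $C$ which contains $\ell$ and
meets each ruling in an open subset of that ruling.
\end{description}
\end{proposition}

\begin{proof}
Let $\Lambda$ be the union of the rulings over the singular points of
$\Gamma$, and put $\tilde\Lambda=\nu^{-1}(\Lambda)$. Each point of
$S\setminus\Lambda$ has exactly one preimage. The set $F=C\cap\Lambda$
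is finite, by \eqref{assume}. If $\Lambda$ is empty, the functions
$g_\xi$ below are absent.

{\em Step 1: an exhaustion of $Y$.}
For each $\xi\in F$ we define a function $r_\xi$ on the rulings which
make up $\Lambda$. If $\xi\neq o$, then $\xi$ lies on a single ruling.
On this ruling $r_\xi$ is the $m$-th power of a coordinate with a zero
at $o$ and a pole at $\xi$. On the other rulings $r_\xi=0$. If
$\xi=o$, then on each ruling $r_\xi$ is a coordinate with a pole at $o$.

Let $\mu$ be a component of $\tilde\Lambda$. On $\mu\cap Y$ put
\[
g_\xi=\begin{cases}
r_\xi\circ\nu,&\text{if $\mu\cap D$ contains a point over $\xi$,}\\
0,&\text{otherwise.}
\end{cases}
\]
This function is regular on $\mu\cap Y$, since its only possible pole
lies in $D$. If $\tilde o\notin Y$, the curves $\mu\cap Y$ are
disjoint. If $\tilde o\in Y$, then $o\notin F$, and $g_\xi$ vanishes at
$\tilde o$ to order at least $m$ on every branch. Hence, for large $m$,
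$g_\xi$ is regular on the reduced curve $\tilde\Lambda\cap Y$. By Claim
\ref{affine} it extends to a regular function on $Y$, which we denote
by the same letter.

At each point of $\mu\cap D$, one of the functions $g_\xi|_\mu$ has a
pole. Thus $g=(g_\xi):\tilde\Lambda\cap Y\to\C^F$ is proper, and
therefore finite. Let $I$ be the ideal of $\tilde\Lambda\cap Y$ in the
coordinate ring of $Y$, and let $x_1,\dots,x_s$ generate this ring.
Each $x_i$ is integral over $\C[g]$ modulo $I$. So there are
polynomials $P_i$, monic in the first variable, with $P_i(x_i,g)\in I$.
Let $(h_l)$ be the finite family of elements of $I$ consisting of
\begin{itemize}
\item a set of generators of $I$,
\item the products of these generators with $x_1,\dots,x_s$,
\item the functions $P_i(x_i,g)$.
\end{itemize}
Put
\[
\Psi=\max_{\xi\in F}|g_\xi|^2+\sum_l|h_l|^2 .
\]
Where $\Psi$ is bounded, the $x_i$ are bounded too. So $\Psi$ is an
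exhaustion of $Y$. Setting $\Psi=+\infty$ on $D$, we get a continuous
function $\tilde S\to[0,+\infty]$.

{\em Step 2: the set $T$.}
Choose $R_0$ so large that
\begin{itemize}
\item the sets $\{|r_\xi|^2>R_0\}\subset\Lambda$, for $\xi\in F$, are
pairwise disjoint;
\item $\Psi\leq R_0$ on the finite set
$Y\cap\nu^{-1}(C\cup Z\cup\{o\})$.
\end{itemize}
We claim that
\begin{equation}\label{gap}
\nu(y)=\nu(y'),\quad\Psi(y)>R_0,\quad\Psi(y')>R_0
\quad\Longrightarrow\quad\Psi(y)=\Psi(y').
\end{equation}
We may assume $y\neq y'$, so that $x=\nu(y)$ lies in $\Lambda$. If
$x\in C$, then both points lie in $D$, and both values are $+\infty$.
If $x\notin C$, then the $h_l$ vanish at $y$ and $y'$. Both values are
then equal to $|r_\xi(x)|^2$, for the unique $\xi$ with
$|r_\xi(x)|^2>R_0$. This proves \eqref{gap}.

Fix $R>R_0$, and put $\tilde T=\{\Psi>R\}$ and $T=\nu(\tilde T)$. Then
$C\subset T\subset S\setminus Z$. By \eqref{gap}, each preimage of a
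point $x\in T$ either lies in $\tilde T$ or satisfies $\Psi\leq R_0$.
In the second case it has a neighbourhood disjoint from $\tilde T$.
Since $\nu$ is finite, the germ of $T$ at $x$ is a union of
irreducible components of the germ of $S$. So $T$ is a locally closed
analytic set of pure dimension two.

For the same reason, $\Psi-R$ descends from $\tilde T$ to a continuous
function $\psi:T\to(0,+\infty]$, which is infinite exactly on $C$. For
$s>0$ the set $\{\psi\geq s\}=\nu(\{\Psi\geq R+s\})$ is compact. The
intersection of $T$ with a ruling is open in the ruling, because each
component of the preimage of the ruling is mapped onto it
homeomorphically.

{\em Step 3: $\psi$ is strictly psh.}
The surface $\tilde T\setminus D$ does not contain $\tilde o$, so it is
smooth. Outside $\tilde\Lambda$ some generator of $I$ is non-zero, and
therefore the map $(h_l)$ is an immersion. Hence $\Psi$ is strictly psh
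there.

Now let $y\in\tilde T\setminus D$ lie on a component $\mu$ of
$\tilde\Lambda$. Near $y$ we have $\Psi=|g_\xi|^2+\sum|h_l|^2$ for a
single $\xi$. The common kernel of the $dh_l$ at $y$ is the tangent
line to $\mu$. The differential $dg_\xi$ does not vanish on this line,
because $r_\xi$ has no critical points other than its zero and its
pole. So $\Psi$ is strictly psh at $y$ as well.

Let $x\in T\setminus C$, and let $\zeta$ be local coordinates of
$\PP^3$ at $x$. For small $\epsilon>0$, the function
$\Psi-\epsilon|\zeta\circ\nu|^2$ is psh near all preimages of $x$ in
$\tilde T$. Every holomorphic disc in $T$ lifts locally to $\tilde T$.
A disc contained in $\Lambda$ lifts to one of the curves $\mu$, and any
other disc lifts by the universal property of normalization. By Theorem
\ref{quoted} (i), the function $\psi-\epsilon|\zeta|^2$ is psh on $T$
near $x$.

We have shown that $T$ is a sheet. It shrinks to $C$ as $R\to\infty$,
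which proves (i).

{\em Step 4: adding a ruling.}
Under the assumptions of (ii) we have $\tilde o\in D$. Hence
$\nu^{-1}(\ell)\cap Y$ and $(\tilde\Lambda\cup\nu^{-1}(Z))\cap Y$ are
{\em disjoint} closed subvarieties of the affine surface $Y$. Choose a
regular function $h_0$ on $Y$ which equals $\sqrt{R+1}$ on the first
and vanishes on the second. Add $h_0$ to the family $(h_l)$.

The set $Y\cap\nu^{-1}(C)$ is contained in $\tilde\Lambda$, so the
conditions imposed on $R_0$ still hold. Steps 2 and 3 apply with the
same $R_0$ and $R$, and the resulting sheet contains $\ell$.
\end{proof}

\section{The complement of a connected curve in $\PP^3$}

\subsection{The statement and the choice of a projection}

\begin{theorem}\label{three}
Let $A\subset\PP^3$ be a connected curve. Then $\PP^3\setminus A$ is
2-complete.
\end{theorem}

The proof occupies this section. We shall verify the assumptions of
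Theorem \ref{gluing}.

Let $C_1$ be an irreducible component of $A$ of maximal degree, and let
$p\in C_1$ be a general point. In particular, $p$ lies on no other
component. Denote by $\pi:\PP^3\setminus\{p\}\to\PP^2$ the projection
from $p$. If $C_1$ is not a line, let $S_1$ be the cone over $C_1$ with
vertex $p$. If $C_1$ is a line, let $S_1$ be any plane containing it.
In both cases $S_1$ is a cone with vertex $p$ over an irreducible plane
curve $\Gamma_1$. Let $A_1$ be the union of the components of $A$
contained in $S_1$. The pair $(S_1,A_1)$ satisfies \eqref{assume}.

\begin{claim}\label{birational}
For general $p\in C_1$, the projection $\pi$ is birational onto its
image on each component $C$ of $A$ which is not contained in $S_1$.
\end{claim}

\begin{proof}
This is clear if $C$ is a line, because $p\notin C$. Assume that
$\deg C>1$. Then $\deg C_1>1$ as well.

Suppose that $C$ lies in a plane $\Pi$. If $C_1\subset\Pi$, then
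$S_1=\Pi\supset C$, which is excluded. So a general $p\in C_1$ lies
outside $\Pi$, and $\pi$ is injective on $C$.

Suppose that $C$ lies in no plane. By a theorem of B. Segre (see
\cite{CC}), there are only finitely many points of $\PP^3\setminus C$
from which such a curve is projected non-birationally.
\end{proof}

Let $A_2,\dots,A_k$ be the irreducible components of $A$ not contained
in $S_1$. Since $A$ is connected, we can number them so that for each
$j\geq2$ there is a point
\[
a_j\in A_j\cap(A_1\cup\dots\cup A_{j-1}).
\]
Let $\ell_j$ be the line through $p$ and $a_j$. The set
\[
Z_1=\big(S_1\cap(A_2\cup\dots\cup A_k)\big)\setminus A_1
\]
is finite and does not contain $p$. Choose a ruling $\ell$ of $S_1$
which does not meet $Z_1$ and is not contained in $A_1\cup\Sing S_1$.
Let $t\in\PP^2$ be its image. Admissible functions will be taken with
respect to this point $t$.

\subsection{Construction of the tubes}

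\begin{proposition}\label{induction}
There are tubes $(H_j,\rho_j,N_j)$ around $A_j$, with edges $e_j$, and
admissible functions $u_j$, for $j=1,\dots,k$, such that
$\ell\subset H_1^\circ$ and the following conditions hold.
\begin{description}
\item[(i)] $N_j\cap A_i=\emptyset$ and $e_j\cap\ell_i=\emptyset$ for
$i>j$.
\item[(ii)] $H_j\cap e_i=\emptyset$ for $i<j$.
\item[(iii)] The function $u_j$ is strictly psh on
\[
K_j=\pi\big((e_1\cup\dots\cup e_j)\setminus O_j\big),
\quad\text{where }O_j=H_1^\circ\cup\dots\cup H_j^\circ .
\]
\end{description}
\end{proposition}

Since $\ell\subset O_j$, the set $K_j$ is a compact subset of
$\PP^2\setminus\{t\}$.

\begin{proof}
{\em The first tube.}
Proposition \ref{cone} (ii) gives a sheet $T\subset S_1\setminus Z_1$
around $A_1$ which contains $\ell$. Apply Lemma \ref{tube} with
$L=\ell$, and let $E\subset T\setminus(A_1\cup\ell)$ be the resulting
compact set. Then $\pi(E)$ is a compact subset of
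$\Gamma_1\setminus\{t\}$. Proposition \ref{plane}, with $K=\emptyset$
and $K'=\pi(E)$, gives an admissible function $u_1$ which is strictly
psh on $\pi(E)$.

For each $i\geq2$, the closure of $\ell_i\setminus T$ does not meet $E$.
Indeed, if $\ell_i\subset S_1$, then $\ell_i\setminus T$ is closed, by
Proposition \ref{cone} (ii). Otherwise $\ell_i$ meets $S_1$ only at the
point $p\notin E$. Hence
\[
W_2=\{x\notin\ell\ |\ dd^cu_1>0\text{ at }\pi(x)\}
\setminus\bigcup_{i\geq2}\overline{\ell_i\setminus T}
\]
is an open neighbourhood of $E$. Take the tube provided by Lemma
\ref{tube} for this $W_2$, with $W_1=\PP^3$ and
$B=A_2\cup\dots\cup A_k$. We have $N_1\cap B=\emptyset$ and
$e_1\subset W_2\setminus T$. This gives (i) and (iii).

{\em The function $u_j$, for $j\geq2$.}
Suppose that the first $j-1$ steps have been done. Put
\[
\Gamma_j=\pi(A_j),\qquad K'=\pi(A_j\setminus O_{j-1}).
\]
Then $\Gamma_j$ is an irreducible curve, and $K'$ is a compact subset
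of $\Gamma_j\setminus\{t\}$. We claim that
\begin{equation}\label{disc}
\Gamma_j\not\subset K_{j-1}\cup K'.
\end{equation}
The point $a_j$ lies on one of the earlier curves, so
$a_j\in O_{j-1}$. By (i), the line $\ell_j$ meets none of
$e_1,\dots,e_{j-1}$, so $\pi(a_j)\notin K_{j-1}$. Both conditions are
open, and they hold for all $y\in A_j$ close to $a_j$. By Claim
\ref{birational}, we can choose such a $y$ which is the only point of
$A_j$ over $\pi(y)$. Then $\pi(y)\notin K_{j-1}\cup K'$, and
\eqref{disc} follows.

Proposition \ref{plane}, applied to $u_{j-1}$, now gives an admissible
function $u_j$ which is strictly psh on $K_{j-1}\cup K'$.

{\em The tube $H_j$, for $j\geq2$.}
Consider the open set
\[
W_1=\big(O_{j-1}\cup\{x\notin\ell\ |\ dd^cu_j>0\text{ at }\pi(x)\}\big)
\setminus(e_1\cup\dots\cup e_{j-1}).
\]
It contains $A_j$, by the choice of $u_j$ and by (i). Put
$B=\bigcup_{i>j}(A_i\cup\ell_i)$. The curve $A_j$ is not a component of
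$B$, because $p\notin A_j$.

Let $S_j$ be the cone over $A_j$ with a general vertex
$o\in\PP^3\setminus A_j$. This cone contains no component of $B$.
Indeed, it contains a given point $y\notin A_j$ only if $o$ lies on
the cone over $A_j$ with vertex $y$. So the set
$Z_j=(S_j\cap B)\setminus A_j$ is finite.

By Proposition \ref{cone} (i), there is a sheet
$T\subset(S_j\cap W_1)\setminus Z_j$ around $A_j$. Lemma \ref{tube},
with $L=\emptyset$ and $W_2=\PP^3$, gives a tube around $A_j$ such that
$H_j\subset W_1$ and $N_j\cap B=\emptyset$. Conditions (i) and (ii)
follow at once. Condition (iii) holds because
$K_j\subset K_{j-1}\cup\pi(W_1\setminus O_{j-1})$.
\end{proof}

\subsection{The function outside the tubes}

The tubes of Proposition \ref{induction} satisfy assumption (a) of
Theorem \ref{gluing}. It remains to verify (b).

Put $u=u_k$ and $M=\PP^3\setminus O_k$. The set $M$ is compact and does
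not meet $\ell$. Choose coordinates with $p=[0:0:0:1]$. The function
\[
\sigma=\frac{|z_3|^2}{|z_0|^2+|z_1|^2+|z_2|^2}
\]
is smooth on $\PP^3\setminus\{p\}$ and strictly subharmonic on each
fibre of $\pi$. Near $M$ define
\[
\phi_0=b\,u\circ\pi+\sigma,
\]
where $b$ is a large constant.

Let $x\in M$, and let $\Pi$ be a subspace of the tangent space of
$\PP^2$ at $\pi(x)$ on which $dd^cu$ is positive definite. On
$d\pi^{-1}(\Pi)$ the form $\pi^*dd^cu$ is semipositive. Its kernel is
the tangent line to the fibre, where $dd^c\sigma>0$. Hence
$dd^c\phi_0$ has at least $\dim\Pi+1$ positive eigenvalues for all
sufficiently large $b$, uniformly in a neighbourhood of $x$.

Since $u$ is admissible, we can take $\dim\Pi=1$ at every point of $M$.
By Proposition \ref{induction} (iii), we can take $\dim\Pi=2$ at the
points of $M\cap(e_1\cup\dots\cup e_k)$. By compactness, for large $b$
the function $\phi_0$ is 2-convex on $M$ and strictly psh on
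$M\cap(e_1\cup\dots\cup e_k)$. A cut-off extends it from a
neighbourhood of $M$ to a smooth function on $\PP^3$. This is
assumption (b), and Theorem \ref{three} is proved. \qed

\section{Curves in $\PP^n$ and Zariski open subsets of $\PP^3$}

\subsection{Curves in $\PP^n$}\label{higher}

The following two facts are known (compare \cite{P3}). We include their
short proofs.

\begin{lemma}\label{standard}\
\begin{description}
\item[(i)] Let $Y$ be a closed Stein subvariety of a complex manifold
$X$. If $X\setminus Y$ is $q$-complete, then $X$ is $(q+1)$-complete.
\item[(ii)] The total space of a holomorphic line bundle over a
$q$-complete manifold is $q$-complete.
\end{description}
\end{lemma}

\begin{proof}
(i) By Siu's theorem \cite{Siu}, $Y$ has a Stein neighbourhood $V$. Let
$\phi_1$ be a $q$-convex exhaustion of $X\setminus Y$, and $\phi_2$ a
strictly psh exhaustion of $V$. Extend both to $X$ by $+\infty$. The
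extensions are continuous, and at each point one of them is finite.
Hence $\rmin(\phi_1,\phi_2)$ is a smooth exhaustion of $X$. By
\eqref{min}, it is $(q+1)$-convex.

(ii) Let $\phi$ be a $q$-convex exhaustion of the base. Choose a
Hermitian metric on the bundle, written locally as $|w|^2e^h$. Multiply
it by $e^{\chi\circ\phi}$, with $\chi$ convex and rapidly increasing.
We may then assume that at each point of the base, $dd^ch$ and
$dd^c\phi$ are positive on a common subspace of codimension $q-1$. On
the preimage of this subspace, the Levi form of the exhaustion
$\phi+|w|^2e^h$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be connected. For $n=2$ the complement is affine, and for $n=3$
we apply Theorem \ref{three}. Let $n\geq4$, and argue by induction.

The secant lines of $A$ sweep out a set of dimension at most 3. Choose
a point $o\notin A$ which lies on none of them. The projection from $o$
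maps $A$ bijectively onto a connected curve $A'\subset\PP^{n-1}$. Let
$S\subset\PP^n$ be the cone over $A$ with vertex $o$. Then
$\PP^n\setminus S$ is the total space of $\mathcal O(1)$ over
$\PP^{n-1}\setminus A'$. By the induction hypothesis and Lemma
\ref{standard} (ii), it is $(n-2)$-complete.

Let $S^+\subset\PP^{n+1}$ be the set of points $[z:s]$ such that $z=0$
or $[z]\in A$. Regard $o$ as a vector. The linear projection
$[z:s]\mapsto[z+so]$ is a finite surjective morphism $S^+\to S$. Since
$o$ lies on no secant line, the preimage of $A$ is the hyperplane
section $\{s=0\}$. Thus $S\setminus A$ is the image of an affine
variety under a finite morphism, and it is affine by Chevalley's
theorem (\cite[Exercise III.4.2]{H2}). By Lemma \ref{standard} (i),
$\PP^n\setminus A$ is $(n-1)$-complete.

Conversely, suppose that $X=\PP^n\setminus A$ is $(n-1)$-complete.
After a small perturbation the exhaustion is a Morse function. Its Levi
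form has two positive eigenvalues, so its critical points have index at
most $2n-2$. By Lefschetz duality,
\[
\tilde H^0(A,\mathbb Z)\cong H^1(\PP^n,A;\mathbb Z)
\cong H_{2n-1}(X,\mathbb Z)=0 .
\]
Hence $A$ is connected.
\end{proof}

\begin{remark}
By \cite{AG}, for a connected curve $A$ we get
$H^{n-1}(\PP^n\setminus A,\mathcal F)=0$ for every coherent analytic
sheaf $\mathcal F$ on $\PP^n\setminus A$. The sheaf does not have to
extend across $A$.
\end{remark}

\subsection{Zariski open subsets of $\PP^3$}\label{zariski}

\begin{proof}[Proof of Corollary \ref{classif}]
The manifold $X=\PP^3\setminus A$ is 3-complete by \cite{GW}. If $A$ has
pure dimension two, then $X$ is affine. Otherwise $X$ is not Stein, by
Hartogs' theorem.

If $A$ is a point, then $X$ contains a plane, so it is not 2-complete.
If $A$ is disconnected, then $X$ is not 2-complete, by the duality
argument above.

In the remaining cases $A$ is connected and has no isolated points. If
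$A$ is a curve, we apply Theorem \ref{three}. Otherwise $A$ is the union
of a surface $\Delta$ and a curve $B$. This case is covered by
\cite{CD}, and it can be seen directly as follows. A general surface
$S\supset B$ of high degree has isolated singularities, so it is normal.
The complement of a pure one-dimensional analytic subset in a normal
Stein surface is Stein (\cite{Sim}). Therefore
$S\cap X=(S\setminus\Delta)\setminus B$ is Stein. Since $X\setminus S$
is affine, $X$ is 2-complete by Lemma \ref{standard} (i).
\end{proof}

\end{document}
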